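\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Four}{Four}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fF}{\mathfrak F}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}

\begin{document}
\title{Automorphic sheaves for $GL_n$ are tame\\ in large characteristic}
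\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $\ell$-adic complex with nilpotent singular support on the moduli stack of rank $n$ bundles on a curve of genus $g$ is tamely ramified once the characteristic exceeds a bound depending only on $n$ and $g$. The bound must grow with $g$: in characteristic $p\le g+1$, the Hecke eigensheaves of irreducible local systems of rank $n\ge2$ on a general curve of genus $g\ge2$ are wildly ramified.
\end{abstract}

Let $X$ be a connected smooth projective curve of genus $g$ over an algebraically closed field $k$, and let $\Bun_n$ be the stack of vector bundles of rank $n$ on $X$. A complex on $\Bun_n$ is called \emph{nilpotent} if its singular support consists of nilpotent Higgs fields. Following Laumon \cite{La2}, such complexes form the automorphic side of the geometric Langlands correspondence \cite{AGKRRV}, \cite{GR}.

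In characteristic $0$, Beilinson and Drinfeld conjectured that Hecke eigensheaves have regular singularities \cite[5.2.7]{BD}. Arinkin, Gaitsgory, Kazhdan, Raskin, Rozenblyum and Varshavsky proved this for all nilpotent $\mathcal D$-modules and every reductive group \cite[\S16.5]{AGKRRV}. In characteristic $p>0$, the counterpart of regularity is \emph{tameness}: the pull-back to every curve mapping to $\Bun_n$ should be tamely ramified (Definition \ref{dftame}). This is a condition on the monodromy of the automorphic sheaf itself, and no level structure on $X$ is involved. We show that the $\ell$-adic counterpart of the regularity theorem for $GL_n$ is true for large $p$ and false when $p$ is small compared with the genus.

\begin{thm}\label{thmtame}
For $n\ge1$ and $g\ge0$, there is an integer $p_0(n,g)$ with the following property. Let $X$ be a connected smooth projective curve of genus $g$ over an algebraically closed field $k$ of characteristic $p>p_0(n,g)$. Let $\ell\ne p$ be a prime and let $\cF$ be a nilpotent $\Ql$-complex on $\Bun_n$.

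{\rm 1.} The complex $\cF$ is tame.

{\rm 2.} For every separated scheme $Z$ of finite type over $k$ and every morphism $z\colon Z\to\Bun_n$, we have
\begin{equation}\label{eqint}
\chi_c(Z,z^*\cF)=\sum_{m\in\mathbf Z}m\cdot
\chi_c\bigl(\{y\in Z\mid \chi(\cF_{z(y)})=m\}\bigr).
\end{equation}
\end{thm}

For an irreducible local system $E$ of rank $n$ on $X$, let $\Aut_E$ be the Hecke eigensheaf constructed in \cite{FGV2} and \cite{Ga}.

\begin{thm}\label{thmwild}
Let $n\ge2$ and $g\ge2$, and let $k$ have characteristic $p$ with $0<p\le g+1$. Assume that $X$ has a point $x$ with $h^0(X,\mathcal O(gx))=1$. Then, for every irreducible local system $E$ of rank $n$ on $X$, the complex $\Aut_E$ is not tame.
\end{thm}

The assumption on $X$ holds for hyperelliptic curves, and hence for general curves. The complex $\Aut_E$ is nilpotent at least when $p$ is large with respect to $n$ \cite[\S14.4]{AGKRRV}. Thus, for $n\ge2$, the bound $p_0(n,g)$ tends to infinity with $g$.

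In characteristic $p$, the characteristic cycle \cite{Sa} of a complex does not in general determine the Euler characteristics of its stalks, even on a curve. Theorem \ref{thmtame} implies that it does so for nilpotent complexes.

\begin{cor}\label{corcc}
Assume $p>p_0(n,g)$. For nilpotent complexes $\cF$ and $\cF'$ on $\Bun_n$, possibly for different primes $\ell$, the following are equivalent.

{\rm (1)} $CC\,\cF=CC\,\cF'$.

{\rm (2)} $\chi(\cF_y)=\chi(\cF'_y)$ for every $y\in\Bun_n(k)$.

{\rm (3)} $\chi_c(Z,z^*\cF)=\chi_c(Z,z^*\cF')$ for every $z\colon Z\to\Bun_n$ as in Theorem {\rm\ref{thmtame}.2}.
\end{cor}

The proof for $\mathcal D$-modules applies infinitely many Hecke functors to delta sheaves, and uses that direct images preserve regularity. Direct images do not preserve tameness, and each Hecke functor may exclude new primes. Nor does tameness follow from the description in \cite{GR} of nilpotent complexes by nearby cycles from characteristic $0$, since nearby cycles can be wild.

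We instead recover a nilpotent complex, on any substack of finite type, from lisse sheaves on powers of $X$ by operations that are independent of $p$. For this we apply the Fourier expansion of Piatetski-Shapiro and Shalika, in the geometric form of \cite{La2} and \cite{FGV2}, to an arbitrary complex and keep the degenerate terms. Each operation preserves tameness for almost all $p$. Results of this last kind go back to Katz \cite[\S\S4.7--4.8]{Ka}; see also \cite{Or}. We prove the version we need by reading off Swan conductors from Euler characteristics, as in \cite[\S3]{SY}.

Section 1 treats tameness uniformly in $p$. In Section 2, we show that uniform tameness can be tested on Whittaker coefficients. In Section 3, we construct a wildly ramified pencil on $X$ and prove Theorem \ref{thmwild}. In Section 4, we study the constant terms and Whittaker coefficients of nilpotent complexes, and prove Theorem \ref{thmtame} and Corollary \ref{corcc}.

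\section{Tame complexes}

From now on, $k$ denotes an algebraically closed field of characteristic $p>0$. Stacks are algebraic and locally of finite type over the base. A \emph{complex} on a stack over $k$ is a $\Ql$-complex, with $\ell\ne p$, whose pull-back to every scheme of finite type is bounded and constructible. We call it \emph{lisse} if its cohomology sheaves are lisse. We omit Tate twists, and write $\cK\approx\cK'$ for an isomorphism up to a locally constant shift. The Artin--Schreier sheaf of a non-trivial character $\psi$ of $\mathbf F_p$ is denoted by $\cL_\psi$.

\begin{defn}[cf.\ \cite{KS}]\label{dftame}
A complex $\cK$ on a stack $\cY$ over $k$ is \emph{tame} if the following holds for every smooth connected curve $C$ over $k$ and every morphism $c\colon C\to\cY$. The wild inertia groups at all points of the smooth compactification of $C$ act trivially on the generic stalks of all the sheaves $\mathcal H^q(c^*\cK)$.
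\end{defn}

Taking invariants under wild inertia is an exact functor. Hence tameness is preserved by cones. It is also preserved by pull-backs, and it can be checked on the parts of a finite partition into locally closed substacks.

A \emph{good compactification} of a smooth scheme over a field is a smooth proper compactification whose boundary is a divisor with simple normal crossings.

\begin{lem}\label{lmchi}
Let $S$ be a smooth scheme over $k$ admitting a good compactification, and let $\cL$ be a tame lisse sheaf of rank $r$ on $S$. For every separated scheme $Z$ of finite type over $k$ and every $z\colon Z\to S$, we have
$\chi_c(Z,z^*\cL)=r\cdot\chi_c(Z)$.
\end{lem}

\begin{proof}
Let $\overline\cL$ be the residual sheaf of a lattice in $\cL$. By \cite[Theorem 4.4]{KS}, tameness on all curves implies that $\overline\cL$ is tamely ramified along the boundary divisor. By Abhyankar's lemma, the inertia group at every point of the compactification then acts through a group of order prime to $p$. So $\overline\cL$ and the constant sheaf of rank $r$ have the same wild ramification in the sense of \cite[Definition 5.1]{SY}. The pull-backs of two such sheaves have equal Euler characteristics, by the theorem of Deligne and Illusie \cite[Th\'eor\`eme 2.1]{Il} in the form \cite[Corollary 5.4]{SY}.
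\end{proof}

Let $B$ be a scheme of finite type over $\mathbf Z$ and let $\cY$ be a stack over $B$. A \emph{collection} on $\cY$ is a class $\fF$ of pairs $(b,\cK)$, where $b\colon\Spec k\to B$ is a geometric point and $\cK$ is a complex on the fiber $\cY_b$. The field $k$, its characteristic $p$ and the prime $\ell$ may vary with the pair. Functors are applied to collections member by member.

\begin{defn}\label{dfunif}
A collection $\fF$ on $\cY$ is \emph{uniformly tame} if, for every scheme $Y$ of finite type over $B$ and every $B$-morphism $Y\to\cY$, there are an integer $N\ge1$ and a finite partition of $Y$ into locally closed subschemes $S$ with the following property. For every $(b,\cK)\in\fF$ with $p\nmid N$, the pull-back of $\cK$ to each $S_b$ is lisse and tame.
\end{defn}

If $\cY$ is a scheme of finite type, it suffices to test $Y=\cY$. Uniform tameness is preserved by pull-backs, shifts, cones and extensions by zero.

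\begin{lem}\label{lmdesc}
Let $\fF$ be a collection on $\cY$.

{\rm 1.} Assume that, for every $Y\to\cY$ as above with $Y$ integral and flat over $\mathbf Z$, there is a dominant morphism $Y'\to Y$ of finite type such that the pull-back of $\fF$ to $Y'$ is uniformly tame. Then $\fF$ is uniformly tame.

{\rm 2.} Let $\cY'\to\cY$ be a surjective morphism of stacks over $B$. If the pull-back of $\fF$ to $\cY'$ is uniformly tame, then so is $\fF$.
\end{lem}

\begin{proof}
1. We verify Definition \ref{dfunif} by noetherian induction on $Y$. A component lying over a single prime is handled by multiplying $N$ by that prime. It therefore suffices to treat a dense open subscheme of an integral $Y$ flat over $\mathbf Z$.

The function field of $Y$ has characteristic $0$. Choosing a closed point of the generic fiber of $Y'\to Y$, we find a dense open $U\subset Y$ and a finite \'etale Galois covering $U'\to U$ such that $U'\to Y$ factors through $Y'$. After shrinking $U$, there is an integer $N$ such that the members of $\fF$ with $p\nmid N$ are lisse and tame on the fibers of $U'$. We may assume that the degree of $U'\to U$ divides $N$. Both properties descend along a Galois covering of degree prime to $p$, so they hold on the fibers of $U$.

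2. Apply 1, taking for $Y'$ an affine smooth chart of $Y\times_\cY\cY'$ that meets the generic fiber over $Y$.
\end{proof}

In Lemma \ref{lmdesc}.2, the stack $\cY'$ may be an infinite disjoint union.

\begin{prop}\label{prdirect}
Let $f\colon Y\to Z$ be a separated morphism of schemes of finite type over $B$. If $\fF$ is uniformly tame on $Y$, then $Rf_!\fF$ is uniformly tame on $Z$.
\end{prop}

\begin{proof}
By partitioning $Y$ and $Z$ into affine schemes and factoring $f$, we reduce to the projection $f\colon\mathbf A^1_Z\to Z$. By proper base change and Lemma \ref{lmdesc}.1, we may assume that $Z$ is integral and flat over $\mathbf Z$, and we may replace $Z$ by any scheme of finite type dominating it. Hence we may assume that there are $m$ disjoint sections of $f$, with complement $U$, such that the members of $\fF$ with $p\nmid N$ are lisse and tame on the fibers $U_b$.

The contribution of each section to $Rf_!\fF$ is a pull-back of $\fF$. It remains to show that, for a tame lisse sheaf $\cL$ of rank $r$ on $U_b$, the sheaves $\mathcal R^q=R^q(f|_{U_b})_!\cL$ are lisse and tame. They vanish for $q\ne1,2$.

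The total Swan conductor of $\cL$ on the fibers of $U_b\to Z_b$ is a constructible function. It is zero at closed points, and hence everywhere. By the theorem of Deligne and Laumon \cite[Th\'eor\`eme 2.1.1]{La1}, the extension of $\cL$ by zero to $\mathbf P^1_{Z_b}$ is locally acyclic over $Z_b$. So the $\mathcal R^q$ are lisse, and the alternating sum of their ranks is $r(1-m)$.

Let $C\to Z_b$ be a morphism from a smooth connected curve with smooth compactification $\overline C$. The smooth surface $U_C$ has a good compactification. By Lemma \ref{lmchi},
\[
\chi_c(C,\mathcal R^2)-\chi_c(C,\mathcal R^1)=\chi_c(U_C,\cL)=r(1-m)\chi_c(C).
\]
The Grothendieck--Ogg--Shafarevich formula on $C$ now gives
\begin{equation}\label{eqsw}
\sum_{v\in\overline C\setminus C}\Sw_v\mathcal R^1=\sum_{v\in\overline C\setminus C}\Sw_v\mathcal R^2 .
\end{equation}
Over a dense open subset of $C$, the morphism $U_C\to C$ has a section $\sigma$, and the Gysin map $\sigma^*\cL\to\mathcal R^2$ is surjective. Hence the right hand side of (\ref{eqsw}) is zero. The terms on the left are non-negative, so they all vanish.
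\end{proof}

For a complex $\cK$ on a vector bundle $\mathbf E\to Z$, let $\Four(\cK)$ be its Fourier transform on the dual bundle $\mathbf E^\vee$. We call $\cK$ \emph{homogeneous} if it is a pull-back from $[\mathbf E/\Gm]$. In that case $\Four(\cK)$ is homogeneous too.

\begin{lem}\label{lmfour}
{\rm 1.} Let $Z$ be of finite type over $B$. A collection $\fF$ of homogeneous complexes on $\mathbf E$ is uniformly tame if and only if $\Four(\fF)$ is.

{\rm 2.} Let $Z$ be of finite type over $k$ and let $\cK$ be a tame homogeneous complex on $\mathbf E$. Assume either that $\mathbf E$ has rank $1$, or that $\mathbf E$ has rank $2$ and $Z=\Spec k$. Then $\Four(\cK)$ is tame.
\end{lem}

\begin{proof}
Outside the zero section, a homogeneous $\cK$ is the pull-back of a complex $\cK'$ on the bundle $\mathbf P$ of lines in $\mathbf E$. Since $\mathbf E\setminus0\to\mathbf P$ has local sections, $\cK'$ inherits tameness or uniform tameness from $\cK$.

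Let $H\subset\mathbf P\times_Z\mathbf E^\vee$ be the incidence locus and let $H^c$ be its complement. Consider the direct image with compact supports of the Fourier kernel under
$(\mathbf E\setminus0)\times_Z\mathbf E^\vee\to\mathbf P\times_Z\mathbf E^\vee$.
Its cohomology sheaves are constant on $H$, where the kernel is trivial. They are also constant on $H^c$, where the pairing trivializes this $\Gm$-torsor. Hence $\Four(\cK)$ is a successive extension of shifts of the following three complexes:
\begin{equation}\label{eqthree}
(\cK|_0)|_{\mathbf E^\vee},\qquad
R(H\to\mathbf E^\vee)_!(\cK'|_H),\qquad
R(H^c\to\mathbf E^\vee)_!(\cK'|_{H^c}).
\end{equation}
Here the vertical bars denote pull-backs. The sheaf $\cL_\psi$ does not occur in (\ref{eqthree}).

1. One implication follows from (\ref{eqthree}) and Proposition \ref{prdirect}. The other follows by Fourier inversion.

2. In rank $1$, the maps from $H$ and $H^c$ to $\mathbf E^\vee$ are immersions, so the complexes (\ref{eqthree}) are tame. In rank $2$, the map $H\to\mathbf E^\vee$ is an isomorphism outside the origin, so the second complex is tame. The second and third complexes form a distinguished triangle with the constant complex $R\Gamma(\mathbf P,\cK')$. Hence the third is tame as well.
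\end{proof}

\section{Whittaker coefficients}

Let $X\to B$ be a family of smooth projective geometrically connected curves of genus $g$, with canonical bundle $\Omega$. We use the same notation for moduli stacks over $B$ and for their geometric fibers.

For a subset $I\subset\{1,\dots,n-1\}$, let $G_I\subset GL_n$ be the standard Levi subgroup with set of simple roots $I$. It is a product of general linear groups. Let $\Bun_I$ be the stack of $G_I$-bundles, and let $\mathcal B_I$ be the stack of $G_I$-bundles with a full flag of subbundles in each factor. A point of $\mathcal B_I$ has graded line bundles $L_1,\dots,L_n$ and extension classes $e_i\in\Ext^1(L_{i+1},L_i)$ for $i\in I$.

Let $\cZ_I$ be the stack of line bundles $L_1,\dots,L_n$ together with morphisms $s_i\colon L_i\to L_{i+1}\otimes\Omega$ for $i\in I$. The $s_i$ are allowed to be zero. Serre duality defines pairings $\langle s_i,e_i\rangle$. Using the diagram
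\[
\Bun_I\xleftarrow{\ \alpha\ }\mathcal B_I\times_{\Bun_\emptyset}\cZ_I\xrightarrow{\ \beta\ }\cZ_I,
\]
we define the \emph{Whittaker coefficient} of a complex $\cF$ on $\Bun_I$ by
\[
\Wh(\cF)=R\beta_!\Bigl(\alpha^*\cF\otimes\cL_\psi\bigl(\textstyle\sum_{i\in I}\langle s_i,e_i\rangle\bigr)\Bigr).
\]

For $J\subset I$, let $P\subset G_I$ be the standard parabolic subgroup with Levi factor $G_J$. The \emph{constant term} $\CT_J(\cF)$ is obtained by pull-back and direct image with compact supports along $\Bun_I\leftarrow\Bun_P\to\Bun_J$. The morphisms $\beta$ and $\Bun_P\to\Bun_J$ are composites of vector bundle stacks, so both functors produce complexes in our sense. The stack $\cZ_J$ is the closed substack of $\cZ_I$ where $s_i=0$ for $i\notin J$. Since $\mathcal B_I=\Bun_P\times_{\Bun_J}\mathcal B_J$, base change gives
\begin{equation}\label{eqct}
\Wh(\cF)|_{\cZ_J}\simeq\Wh(\CT_J(\cF)).
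\end{equation}

\begin{prop}\label{prwh}
{\rm 1.} Let $\fF$ be a collection on $\Bun_I$. If $\Wh(\fF)$ is uniformly tame, then so is $\fF$.

{\rm 2.} If a complex $\cF$ on $\Bun_I$ satisfies $\Wh(\cF)=0$, then $\cF=0$.
\end{prop}

\begin{proof}
The argument below is unchanged if every stack is multiplied by a fixed stack of parameters. We may therefore treat the factors of $G_I$ one at a time, and assume $G_I=GL_n$.

For $0\le m\le n$, let $\cY_m$ classify the data $(L_1,\dots,L_m,s_1,\dots,s_{m-1},V',t)$, where $V'$ is a bundle of rank $n-m$ and $t\colon L_m\to V'\otimes\Omega$ is a morphism, omitted if $m=0$. Thus $\cY_0=\Bun_n$ and $\cY_n=\cZ_I$. Over $\cY_m$, consider the stack of filtered bundles $V_1\subset\dots\subset V_m\subset V$ with graded pieces $L_1,\dots,L_m,V'$. Let $e\in\Ext^1(V',L_m)$ be the class of $V/V_{m-1}$. Define $\cF_m$ to be the direct image with compact supports on $\cY_m$ of the pull-back of $\cF$ tensored with
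\[
\cL_\psi\bigl(\langle s_1,e_1\rangle+\dots+\langle s_{m-1},e_{m-1}\rangle+\langle t,e\rangle\bigr).
\]
Then $\cF_0=\cF$ and $\cF_n=\Wh(\cF)$. We show that uniform tameness and vanishing both pass from $\cF_{m+1}$ to $\cF_m$.

Let $\mathcal A$ classify $(L_1,\dots,L_{m+1},s_1,\dots,s_m,V'')$ with $V''$ of rank $n-m-1$. Let $\mathcal E\to\mathcal A$ be the stack of extensions
\[
0\to L_{m+1}\to V'\to V''\to0 .
\]
Taking for $t$ the composite of $s_m$ with the inclusion defines a morphism $u\colon\mathcal E\to\cY_m$. It is surjective. Indeed, if $t\ne0$, we take for $L_{m+1}\otimes\Omega$ the saturation of the image of $t$. Otherwise we take any line subbundle of $V'$. On the other hand, the fibers of $\cY_{m+1}\to\mathcal A$ are the spaces $\Hom(L_{m+1},V''\otimes\Omega)$, which are dual to $\Ext^1(V'',L_{m+1})$.

Consider morphisms $Y\to\mathcal A$ from affine schemes of finite type over $B$ on which the relative $\Hom(V'',L_{m+1})$ and $\Ext^1(V'',L_{m+1})$ are free. By generic freeness, their images cover $\mathcal A$. For such a $Y$, let $\mathbf E\to Y$ be the vector bundle defined by $\Ext^1$. Then $\mathcal E\times_{\mathcal A}Y$ is the quotient of $\mathbf E$ by the trivial action of the vector group defined by $\Hom$, and $\cY_{m+1}\times_{\mathcal A}Y=\mathbf E^\vee$. After pull-back by $u$, we have $\langle t,e\rangle=\langle s_m,e_m\rangle$. Hence base change and the projection formula give
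\[
\cF_{m+1}|_{\mathbf E^\vee}\approx\Four(\cF_m|_{\mathbf E}).
\]

Multiplying an extension class by a scalar changes only the identification of $V'/L_{m+1}$ with $V''$, and $u$ forgets this identification. So $\cF_m|_{\mathbf E}$ is homogeneous. The disjoint union of the schemes $\mathbf E$ maps onto $\cY_m$. Assertion 1 now follows from Lemmas \ref{lmfour}.1 and \ref{lmdesc}.2, and assertion 2 from Fourier inversion.
\end{proof}

Let $\lambda=(\lambda_1,\dots,\lambda_r)$ be a sequence in $\mathbf Z^n$ satisfying $\lambda_{j,i}\le\lambda_{j,i+1}$ for all $j$ and all $i\in I$. Let $X^r_\circ\subset X^r$ be the complement of the diagonals. Define $a_\lambda\colon X^r_\circ\to\cZ_I$ by
\[
L_i=\Omega^{n-i}\bigl(\textstyle\sum_j\lambda_{j,i}x_j\bigr),
\]
with the natural inclusions as the $s_i$. Every line bundle on a curve has a non-zero rational section. Hence the images of the $a_\lambda$ cover the open substack of $\cZ_I$ where no $s_i$ is zero. For $r=0$ we obtain a single point, and we write $\Wh_0(\cF)$ for the stalk of $\Wh(\cF)$ there.

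Let $H_\lambda(\cF)$ be the Hecke transform of $\cF$ on $\Bun_I\times X^r$, normalized as follows. Its stalk at $(V_0,x_1,\dots,x_r)$, with distinct $x_j$, is the cohomology of $\cF\otimes IC$ on the Schubert variety of modifications $V$ of $V_0$ of type bounded by $\lambda_j$ at each $x_j$. Applying $\Wh_0$ in the first variable gives a complex $\Wh_0(H_\lambda(\cF))$ on $X^r$. The next lemma is the geometric Casselman--Shalika formula with moving points.

\begin{lem}[{\rm cf.\ \cite{FGV1}}]\label{lmcs}
There is an isomorphism
\[
a_\lambda^*\Wh(\cF)\approx\Wh_0(H_\lambda(\cF))|_{X^r_\circ}.
\]
If the $\lambda_j$ are all equal, it is equivariant for the symmetric group $S_r$, up to the sign character coming from the shifts.
\end{lem}

\begin{proof}
The right hand side is a direct image with compact supports from the stack of triples $((x_j),V_0,V)$, where $V_0$ carries a flag with graded pieces $\Omega^{n-i}$. This flag induces a flag on $V$, with graded pieces of the form $\Omega^{n-i}(\sum_j\mu_{j,i}x_j)$. The value of $\mu$ defines a finite stratification of the stack.

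On each stratum, we first integrate over $V_0$, keeping the flagged bundle $V$ fixed. The fiber is a product of intersections of a Schubert variety with a semi-infinite orbit, and the integrand is $IC\otimes\cL_\psi$. By \cite[Theorem 1]{FGV1}, the cohomology of the $j$-th factor vanishes unless $\mu_j$ satisfies the same inequalities as $\lambda_j$. In that case it is the space of invariants in the tensor product of the irreducible representation attached to $\mu_j$ with the dual of the one attached to $\lambda_j$. So only the stratum $\mu=\lambda$ contributes.

On this stratum the fiber is a single point: $V_0$ is induced from $V$ by the inclusions
$\mathcal Hom(L_{i'},L_i)\subset\Omega^{i'-i}$, for $i<i'$ in the same block. There the complex $IC$ is constant, and the extension classes of $V_0$ in $H^1(X,\Omega)=k$ are the $\langle s_i,e_i\rangle$. Hence the contribution is $a_\lambda^*\Wh(\cF)$ up to a shift. The construction commutes with permutations of the points.
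\end{proof}

\section{Existence of a wild pencil}

In this section, $X$ is a curve over $k$ satisfying the assumptions of Theorem \ref{thmwild}, and $G_I=GL_n$. We put $d=g+1$.

\begin{lem}\label{lmpencil}
There is a line bundle $A$ of degree $d$ with the following properties.

{\rm (1)} The system $|A|$ is a base point free pencil and defines a separable morphism $\varphi\colon X\to\mathbf P^1$.

{\rm (2)} One fiber of $\varphi$ is $px+y_1+\dots+y_{d-p}$, where the points $x,y_1,\dots,y_{d-p}$ are distinct.

{\rm (3)} $H^0(X,A\otimes\Omega^{-m})=0$ for every $m\ge1$.
\end{lem}

\begin{proof}
Let $x$ satisfy $h^0(gx)=1$, so that $h^1(mx)=g-m$ for $0\le m\le g$. Choose general points $y_j$, and put $D=px+y_1+\dots+y_{d-p}$ and $A=\mathcal O(D)$. Adding a general point to a special divisor lowers $h^1$ by one. Hence $h^1(D-z)=0$ for every point $z$ of $D$. By Riemann--Roch, $h^0(D)=2$ and $h^0(D-z)=1$. So $|A|$ is a base point free pencil satisfying (2).

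If $p<d$, then $\varphi$ is unramified at $y_1$. If $p=d$, an inseparable $\varphi$ would be purely inseparable, which is impossible since $g>0$. This proves (1).

For $m\ge2$, and for $m=1$ with $g>3$, the degree of $A\otimes\Omega^{-m}$ is negative. If $A\otimes\Omega^{-1}$ had a non-zero section, we would have $A=\Omega$ for $g=3$ and $A=\Omega(z)$ for $g=2$. The first bundle has $h^0=3$ and the second has a base point. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thmwild}}]
Put $\cF=\Aut_E$. We use the following properties \cite[\S\S1, 9]{FGV2}, \cite{Ga}. The complex $\cF$ is non-zero, and its constant terms for proper parabolic subgroups vanish. The $i$-th minuscule Hecke functor sends $\cF$ to $\cF\boxtimes\Lambda^iE$. The $d$-fold iterate of the first Hecke functor sends $\cF$ to $\cF\boxtimes E^{\boxtimes d}$, compatibly with the action of $S_d$ over $X^d_\circ$.

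We first check that $\Wh_0(\cF)\ne0$. At fixed points $x_j$, every $H_\lambda$ is a direct summand of a composite of minuscule Hecke functors and inverses of the $n$-th one. So it sends $\cF$ to a direct summand of a finite sum of shifts of $\cF$. If $\Wh_0(\cF)$ were zero, Lemma \ref{lmcs} would show that $\Wh(\cF)$ vanishes where no $s_i$ is zero. It vanishes elsewhere by (\ref{eqct}). This contradicts Proposition \ref{prwh}.2.

Let $A$ be as in Lemma \ref{lmpencil}. Choose a basis $\sigma_0,\sigma_1$ of $H^0(X,A)$ such that the divisor of $\sigma_0$ is the fiber in (2). Put $L_i=\Omega^{n-i}$ for $i<n$ and $L_n=A$. Define $c\colon\mathbf A^1\to\cZ_I$ by
\[
c(t)=(L_1,\dots,L_n;\ 1,\dots,1,\sigma_0+t\sigma_1).
\]
We show that $c^*\Wh(\cF)$ is not tame, and that it would be tame if $\cF$ were.

Take $r=d$ and $\lambda_j=(0,\dots,0,1)$ for every $j$. Then $H_\lambda$ is the $d$-fold iterate of the first Hecke functor, and $a_\lambda$ factors through $X^d_\circ/S_d$. Let $U\subset\mathbf A^1$ be the dense open subset where the divisor of $\sigma_0+t\sigma_1$ is reduced. The restriction $c|_U$ is the composite $U\to X^d_\circ/S_d\to\cZ_I$ defined by this divisor. By Lemma \ref{lmcs}, the stalk of $c^*\Wh(\cF)$ at a geometric generic point $\bar\eta$ is, as a Galois module,
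\begin{equation}\label{eqtensor}
\Wh_0(\cF)\otimes\bigotimes_{y\in\varphi^{-1}(\bar\eta)}E_y ,
\end{equation}
up to a shift and a twist by a character of order at most $2$.

Over the strict henselization of $\mathbf A^1$ at $t=0$, the curve $X$ becomes a disjoint union of strictly local schemes, on which $E$ is constant. Hence the inertia group at $t=0$ acts on (\ref{eqtensor}) by permuting the $p$ factors $E_x$ belonging to $x$. Since $\varphi$ is separable with ramification index $p$ at $x$, some element of wild inertia acts by a $p$-cycle. As $n\ge2$, a $p$-cycle does not act on $E_x^{\otimes p}$ by a scalar. Thus $c^*\Wh(\cF)$ is not tame.

Now assume that $\cF$ is tame. Let $\mathcal N$ be the fiber of $\mathcal B_I\to\Bun_\emptyset$ over $(L_1,\dots,L_n)$. By Serre duality, the assumption $g\ge2$ and Lemma \ref{lmpencil}(3), we have $\Ext^1(L_j,L_i)=0$ for $j\ge i+2$. Therefore
\[
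\mathcal N\to\mathbf E=\prod_{i=1}^{n-1}\Ext^1(L_{i+1},L_i)=\mathbf A^{n-2}\times H^0(X,A)^\vee
\]
is a composite of gerbes under vector groups. It has a section, since $\mathbf E$ is affine. So the pull-back of $\cF$ to $\mathcal N$ descends to a tame complex $\cK$ on $\mathbf E$, and $\Wh(\cF)|_{\mathbf E^\vee}\approx\Four(\cK)$.

Using the automorphisms of the $L_i$, we see that $\cK$ is equivariant for the torus scaling the $n-1$ factors of $\mathbf E$ separately. Take the Fourier transform in each of the first $n-2$ variables in turn, and restrict to $s_i=1$. By the rank one case of Lemma \ref{lmfour}.2, the result is a tame homogeneous complex on the plane $H^0(X,A)^\vee$. By the rank two case, its Fourier transform is tame. Hence $c^*\Wh(\cF)$ is tame, which is a contradiction.
\end{proof}

\section{Nilpotent singular support}

We recall the definition of singular support from \cite{Be}, and from \cite{Ba} for $\ell$-adic coefficients. Let $Y$ be smooth over $k$ and let $C\subset T^*Y$ be closed and conical. A pair of morphisms $h\colon W\to Y$, $f\colon W\to S$ of smooth schemes is \emph{$C$-transversal} if, at every point of $W$, an equality $dh(\xi)=df(\eta)$ with $\xi\in C$ forces $\xi=0$ and $\eta=0$. We have $SS\,\cK\subset C$ if and only if, for every such pair, $f$ is universally locally acyclic relative to $h^*\cK$. On a smooth stack, the singular support is defined on smooth charts.

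A cotangent vector to $\Bun_I$ is a Higgs field $V\to V\otimes\Omega$ on each factor $V$. A complex on $\Bun_I$ is nilpotent if all the Higgs fields in its singular support are nilpotent. We use the following theorem, proved in \cite[\S14.2]{AGKRRV} after Nadler and Yun \cite{NY}. We need it only for $p$ large with respect to $n$.

\begin{thm}\label{thmhecke}
If $\cF$ is nilpotent, then $H_\lambda(\cF)$ lies in the subcategory of ind-constructible complexes on $\Bun_I\times X^r$ generated under colimits by external products $\cF'\boxtimes\mathcal G$, where the cohomology sheaves of $\mathcal G$ are ind-lisse on $X^r$.
\end{thm}

The functor $\Wh_0$ commutes with colimits and sends $\cF'\boxtimes\mathcal G$ to $\Wh_0(\cF')\otimes\mathcal G$. Since $\Wh_0(H_\lambda(\cF))$ is constructible, we conclude that
\begin{equation}\label{eqlisse}
\Wh_0(H_\lambda(\cF))\text{ is lisse on }X^r\text{ if }\cF\text{ is nilpotent.}
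\end{equation}

We also need to know that constant terms preserve nilpotence. We make no claim of novelty for this, but include a proof. It uses the interpretation of constant terms as hyperbolic restrictions, due to Drinfeld and Gaitsgory \cite{DG}.

Let $\Gm$ act on a smooth quasi-projective scheme $Y$ over $k$. Let $Z$ be an open subscheme of the fixed locus and let $Z^+$ be its attractor. The \emph{hyperbolic restriction} $\cK_Z$ of an equivariant complex $\cK$ is obtained by pull-back and direct image with compact supports along $Y\leftarrow Z^+\to Z$.

\begin{lem}\label{lmct}
{\rm 1.} Identify $T^*Z$ with the invariant part of $T^*Y|_Z$. Then $SS\,\cK_Z\subset SS\,\cK\cap T^*Z$.

{\rm 2.} If $\cF$ is nilpotent on $\Bun_I$, then $\CT_J(\cF)$ is nilpotent for every $J\subset I$.
\end{lem}

\begin{proof}
1. The question is local at a point $z\in Z$. On an invariant neighborhood of $z$, choose an equivariant \'etale morphism $Y\to T_zY$, and compose it with the invariant projection to $T_zZ$. Replace $Y$ by $Y\times_{T_zZ}Z$, which is \'etale over $Y$. This does not change the attractor of $Z$ \cite[\S1]{Ri}. We may thus assume that there is a smooth invariant retraction $\rho\colon Y\to Z$.

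Put $C=SS\,\cK$, and let $(h\colon W\to Z,\ f\colon W\to S)$ be $(C\cap T^*Z)$-transversal. Let $h'\colon Y\times_ZW\to Y$ and $f'\colon Y\times_ZW\to S$ be the induced morphisms. Suppose that $dh'(\xi)=df'(\eta)$ with $\xi\in C$ at a point of $W\subset Y\times_ZW$. Then $\xi$ vanishes on the kernel of the tangent map of $\rho$, so $\xi$ lies in $T^*Z$ and $dh(\xi)=df(\eta)$. Hence $\xi=0$ and $\eta=0$.

Transversality is an open condition. So $f'$ is universally locally acyclic relative to $h'^*\cK$ on a neighborhood of $W$, which we may take to be invariant. By base change, $h^*\cK_Z$ is the hyperbolic restriction of $h'^*\cK$ from this neighborhood.

It remains to note that hyperbolic restriction preserves universal local acyclicity over $S$. By \cite[Theorem 4.4]{HS}, this property means that, after base change to any valuation ring of rank one with algebraically closed fraction field, the complex is the direct image of its restriction to the generic fiber. By \cite[Theorem B]{Ri}, extended to $\ell$-adic coefficients by passage to the limit, hyperbolic restriction commutes with both pull-back and direct image along changes of the base. This proves 1.

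2. We write the proof for $G_I=GL_n$. For a product of such groups, take the product of the charts below. Let $V=\bigoplus_aW_a$ be a point of $\Bun_J$. Choose an ample line bundle $\mathcal O(1)$ and an integer $m$ such that every $W_a(m)$ is generated by global sections and has $H^1=0$.

Let $Y$ classify bundles $V'$ of the same rank and degree as $V$ such that $V'(m)$ has these two properties, together with a basis of $H^0(V'(m))$. It is a smooth open subscheme of a Quot scheme, and a $GL_N$-torsor over an open substack of $\Bun_n$. Define charts $Y_a$ at the $W_a$ in the same way, with integers $N_a$ of sum $N$.

Choose a cocharacter of $GL_N$ that is scalar on the blocks of sizes $N_a$, with strictly monotone weights. Then $Z=\prod_aY_a$ is open in the fixed locus of $Y$. Limits in a Quot scheme are associated graded sheaves \cite[Lemma 4.4.3]{HL}. So, for the appropriate order of the weights, $Z^+$ classifies filtered bundles with graded pieces in the charts $Y_a$, together with an adapted basis. Thus $Z^+$ is a torsor over $Z\times_{\Bun_J}\Bun_P$ under the unipotent radical of a parabolic subgroup of $GL_N$. It follows that
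\[
(\cF|_Y)_Z\approx\CT_J(\cF)|_Z .
\]
At a point of $Z$, an invariant covector in $SS(\cF|_Y)$ comes from a nilpotent Higgs field commuting with the cocharacter. Such a field is block diagonal, and its blocks are nilpotent. The assertion now follows from 1.
\end{proof}

Using a Hilbert scheme, we choose $X\to B$ so that $B$ is of finite type over $\mathbf Z$ and every curve of genus $g$ over an algebraically closed field occurs as a geometric fiber.

\begin{prop}\label{prunif}
For every $I$, the collection of all nilpotent complexes on the geometric fibers of $\Bun_I$ is uniformly tame.
\end{prop}

\begin{proof}
By Proposition \ref{prwh}.1, it suffices to treat their Whittaker coefficients. For varying $J\subset I$ and $\lambda$, the morphisms $a_\lambda\colon X^r_\circ\to\cZ_J\subset\cZ_I$ cover $\cZ_I$. By Lemma \ref{lmdesc}.2, it suffices to treat the pull-back by each of them.

Let $\cF$ be nilpotent. By (\ref{eqct}) and Lemma \ref{lmcs},
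\[
a_\lambda^*\Wh(\cF)\approx\Wh_0\bigl(H_\lambda(\CT_J(\cF))\bigr)|_{X^r_\circ}.
\]
By Lemma \ref{lmct}.2 and (\ref{eqlisse}), the right hand side extends to a lisse complex on the proper scheme $X^r_b$. It is therefore lisse and tame.
\end{proof}

The primes excluded in Proposition \ref{prunif} depend on the chart, and $\Bun_n$ is not quasi-compact. To finish, we use constant terms again to reduce to finitely many charts.

\begin{proof}[Proof of Theorem {\rm\ref{thmtame}}]
Put $\delta=\max(0,2g-2)$. For each $J$, let $\mathcal U_J\subset\Bun_J$ be the open substack of tuples $(W_a)$ satisfying
\[
0\le\deg W_a<\operatorname{rank}W_a,\qquad\mu_{\max}(W_a)-\mu_{\min}(W_a)\le n\delta .
\]
It is of finite type over $B$. As in the proof of Lemma \ref{lmct}.2, there is a scheme $Y_J$ of finite type over $B$ that is, over each connected component of $\mathcal U_J$, a torsor under a product of general linear groups.

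By Proposition \ref{prunif}, there are an integer $N$ and finite partitions of the finitely many schemes $Y_J$ such that, if $p\nmid N$, every nilpotent complex on $\Bun_J$ is lisse and tame on the fibers $S_b$ of the parts. After refining the partitions and replacing $N$ by a multiple, we may assume that each such $S_b$ is smooth and has a good compactification. Indeed, let $S$ be integral and flat over $\mathbf Z$. The generic fiber of $S$ over the closure of its image in $B$ has characteristic $0$. By Hironaka's theorem, a dense open subset of this fiber has a good compactification. We spread it out and conclude by noetherian induction. Put $p_0(n,g)=N$.

Now assume $p>N$, let $X=X_b$, and let $\cF$ be nilpotent on $\Bun_n$. Let $z\colon Z\to\Bun_n$ be a morphism from an integral scheme of finite type over $k$. We claim that, on a dense open subset of $Z$, the complex $z^*\cF$ is the pull-back of a lisse tame complex on one of the schemes $S_b$.

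Let $V$ be the bundle on $X_{k(Z)}$ defined by $z$. In its Harder--Narasimhan filtration, keep only the steps at which the slope drops by more than $\delta$. Let $W_1,W_2,\dots$ be the resulting graded pieces, and let $G_J$ be the Levi subgroup given by their ranks. Each $W_a$ satisfies $\mu_{\max}-\mu_{\min}\le n\delta$. For $a<a'$, comparison of slopes gives
\[
\Ext^1(W_{a'},W_a)=\Hom(W_a,W_{a'}\otimes\Omega)^\vee=0 .
\]
Hence $V\simeq\bigoplus_aW_a$.

After shrinking $Z$, this decomposition and this vanishing hold over $Z$, and we obtain a morphism $w\colon Z\to\Bun_J$. The stack $Z\times_{\Bun_J}\Bun_P$ is then the classifying stack of a successive extension of vector groups over $Z$. Therefore
\[
z^*\cF\approx w^*\CT_J(\cF).
\]

Twisting each factor by a suitable line bundle on $X$ defines an automorphism $\tau$ of $\Bun_J$ such that $\tau^{-1}w$ sends the generic point of $Z$ into $\mathcal U_J$. This automorphism preserves nilpotent Higgs fields. So $\tau^*\CT_J(\cF)$ is nilpotent by Lemma \ref{lmct}.2. Torsors under general linear groups are Zariski locally trivial. Hence, after shrinking $Z$ again, $\tau^{-1}w$ lifts to $Y_J$ and the lift factors through some $S_b$. This proves the claim.

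Taking for $Z$ a curve, we obtain assertion 1. By Lemma \ref{lmchi}, the claim also gives (\ref{eqint}) on a dense open subset of any integral $Z$. Both sides of (\ref{eqint}) are additive, so assertion 2 follows by noetherian induction.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{corcc}}]
Characteristic cycles are taken on smooth charts and are defined by reduction modulo $\ell$ in the Grothendieck group. This reduction preserves the Euler characteristics of all pull-backs. By \cite[Proposition 3.4]{SY}, two complexes on a smooth scheme have the same characteristic cycle if all their pull-backs have equal Euler characteristics. Hence (3) implies (1). By Theorem \ref{thmtame}.2, (2) implies (3).

Assume (1). Suppose that the constructible function $y\mapsto\chi(\cF_y)-\chi(\cF'_y)$ is not identically zero on some smooth chart $Y$. After shrinking $Y$, it equals a constant $m\ne0$ on a non-empty smooth connected closed subscheme $S$, and vanishes elsewhere. By symmetry, we may assume $m>0$. Let $\mathcal G$ be the constant sheaf of rank $m$ on $S$, extended by zero. By (\ref{eqint}), all pull-backs of $\cF|_Y$ and of $\cF'|_Y\oplus\mathcal G$ have equal Euler characteristics. So \cite[Proposition 3.4]{SY} and (1) give $CC\,\mathcal G=0$. This contradicts $CC\,\mathcal G=\pm m[T^*_SY]$, and (2) follows.
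\end{proof}

Two questions are left open. First, the proof gives no explicit upper bound for $p_0(n,g)$, so we do not know whether the linear growth in $g$ forced by Theorem \ref{thmwild} is the true order of magnitude. Second, the regularity theorem of \cite{AGKRRV} holds for every reductive group, whereas Proposition \ref{prwh} rests on a Fourier expansion particular to $GL_n$. We have not proved Theorem \ref{thmtame} for other groups.

\end{document}
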